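# The density is constant along minimizing geodesics in limits of Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Wang proved that the regular part of each negative time slice of a tangent flow is geodesically convex. We prove that the entropy density is constant along the interior of every minimizing geodesic of such a slice, including geodesics inside the singular set. We also remove self-similarity. In every noncollapsed Ricci flow limit space, the regular part is convex for Perelman's $\mathcal L$-length, and almost every time slice is weakly convex. The main tool is a Harnack inequality for the pointed Nash entropy along almost minimizing curves of a closed Ricci flow.

## 1. Introduction

### 1.1 Setting and known results

Let $(M^n,g(t))$ be a Ricci flow on a closed connected manifold. For $\tau=t-s>0$, the conjugate heat kernel measure and the pointed Nash entropy are
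$$d\nu_{x,t;s}=(4\pi\tau)^{-n/2}e^{-f}\,dg_s,\qquad \mathcal N_{x,t}(\tau)=\int f\,d\nu_{x,t;s}-\frac n2 .$$

A *noncollapsed Ricci flow limit space* $(Z,d_Z,\mathfrak t)$, in the sense of Fang–Li [FL], is a pointed Gromov–Hausdorff limit of closed flows $(M_i,g_i(t))$ with $\mathcal N\ge -Y$, taken for their spacetime distances $d_i^*$. We discard the initial time slice and call the remaining time interval $I$. The regular part $\mathcal R\subset Z$ is a smooth Ricci flow spacetime, with smooth convergence maps $\phi_i$ (see §4). The *density*
$$\Theta(z)=\lim_{\tau\searrow0}\mathcal N_z(\tau)\in[-Y,0]$$
is the entropy of the tangent flows at $z$, and $\mathcal R=\{\Theta=0\}$ [B2, FL].

A *Ricci shrinker space* is a limit space, defined for all negative times, whose base point at time $0$ has constant Nash entropy. Every tangent flow is one. Let $X\subset Z_{-1}$ be the metric completion of $(\mathcal R_{-1},g_{-1})$. Let $F\ge 0$ be the soliton potential on $X$, normalized by $R+|\nabla F|^2=F$. For tangent flows, Li and Wang proved that $X=Z_{-1}$, together with the following result.

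> **Theorem** [LW, Theorem 1.2]. In a tangent flow, a minimizing geodesic of $X$ that meets $\mathcal R$ has its interior in $\mathcal R$.

This is the strongest convexity result for Ricci flow limits that I know of. It follows results of Colding–Naber [CN] for noncollapsed Einstein limits, Chen–Wang [CW] for singular Calabi–Yau spaces, and Huang–Li–Wang [HLW] for limits of smooth shrinkers. Under a scalar curvature bound, [CW] and [B3] show that most $\mathcal L$-geodesics avoid the singular set.

The convexity proofs rest on the Colding–Naber continuity of tangent cones, which needs a Ricci or Bakry–Émery lower bound on the slice. A general limit of Ricci flows has no such bound. Even when the bound holds, continuity of tangent cones gives only continuity of $\Theta$ along a singular geodesic.

### 1.2 New results

Let $r_{\rm Rm}$ be the curvature radius, extended by $0$ to singular points.

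**Theorem A.** *Let $Z$ be a Ricci shrinker space, for example a tangent flow. Let $c:[0,1]\to X$ be any constant-speed minimizing geodesic.*

1. *$\Theta\circ c$ is constant on $(0,1)$, and this constant is at least $\Theta(c(0))$ and $\Theta(c(1))$. Hence, for every $\theta$, the set $\{\Theta\ge\theta\}$ contains the interior of every minimizing geodesic that meets it.*
2. *Let $D\ge1$ bound both the length of $c$ and $F\circ c$. Put $\rho=\min\{r_{\rm Rm},1\}$ and $m(s)=\min\{s,1-s\}$. There is $C=C(n,Y,D)$ such that*
$$\rho(c(s'))\ge \big(m(s)\,m(s')\big)^{C}\rho(c(s))\qquad(0<s,s'<1).$$
*If $\rho\ge\rho_0>0$ at both endpoints, then $\rho\ge(\rho_0/2)^C$ along all of $c$.*

The Li–Wang theorem is the case $\theta=0$ of part 1. The density can drop at an endpoint, as a ray from the vertex of $\mathbb R^4/\mathbb Z_2$ shows.

Next we drop self-similarity. Fix a smooth weight $\omega:[a,b]\to(0,\infty)$. For a piecewise $C^1$ curve parametrized by time, with spatial velocity $\dot\gamma$, put
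$$\mathcal L(\gamma)=\int_a^b\omega\,\big(|\dot\gamma|^2+R\big)\,dt .$$
The weight $\sqrt{T-t}$ with $T>b$ gives Perelman's $\mathcal L$-length, and $\omega=1$ gives the steady length $\mathcal L_0$.

Let $L(x,y)$ be the infimum of $\mathcal L$ over curves from $x$ to $y$. The *defect* of $\gamma$ is $\mathcal L(\gamma)-L(\gamma(a),\gamma(b))$. We write $L_i$ for the infimum in $M_i$, and $L_{\mathcal R}\le\infty$ for the infimum over curves in $\mathcal R$.

A *limit minimizer* is a continuous curve $\gamma:[a,b]\to Z$ that is a uniform limit, along a subsequence, of time-parametrized curves in $M_i\times[a,b]$ with bounded $\mathcal L$ and defect tending to $0$.

**Theorem B.** *Let $Z$ be any noncollapsed Ricci flow limit space, and let $[a,b]\subset I$.*

1. *Along every limit minimizer $\gamma$, the density is constant on $(a,b)$ and at least as large as at the endpoints. In particular, if $\gamma$ meets $\mathcal R$, then $\gamma((a,b))\subset\mathcal R$.*
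2. *For all $x\in\mathcal R_a$ and $y\in\mathcal R_b$, we have $L_i(\phi_i x,\phi_i y)\to L_{\mathcal R}(x,y)$. If $L_{\mathcal R}(x,y)<\infty$, it is attained by a smooth curve in $\mathcal R$.*
3. *Every uniform limit of time-parametrized curves in $\mathcal R$ with bounded $\mathcal L$, whose defects relative to $L_{\mathcal R}$ tend to $0$, is a limit minimizer.*

We also treat ordinary geodesics in the time slices. A *worldline* is an integral curve of $\partial_{\mathfrak t}$ in $\mathcal R$.

**Theorem C.** *Let $p_t,q_t$ be two worldlines in any noncollapsed Ricci flow limit space. For almost every $t$ at which they lie in the same component of $\mathcal R_t$:*

- *they are joined by a minimizing geodesic in $\mathcal R_t$;*
- *every minimizing geodesic between them in the metric completion of $\mathcal R_t$ lies in $\mathcal R_t$.*

*Consequently, for almost every $t$, almost every pair of points in a component of $\mathcal R_t$ is joined by a minimizing geodesic in $\mathcal R_t$.*

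The exceptional times in the first statement may depend on the worldlines.

The estimate behind these results needs neither noncollapsing nor an upper curvature bound.

**Theorem D.** *Let $(M^n,g(t))_{t\in[a,b]}$ be a closed Ricci flow with $R\ge-A$. Let $\gamma$ have $\mathcal L(\gamma)\le A$ and defect $\epsilon$. Fix $0<\delta<(b-a)/2$, and put $J=[a+\delta,b-\delta]$ and $N(t,\tau)=\mathcal N_{\gamma(t),t}(\tau)$. There is $C=C(n,\omega,A,\delta)$ such that, for $t,t'\in J$ and $0<\tau'<\tau\le\delta/4$,*
$$\int_J\frac{(\partial_tN)^2}{-\tau\,\partial_\tau N}\,dt\le C\Big(1+\frac\epsilon\tau\Big),\tag{1.1}$$
$$|N(t,\tau)-N(t',\tau)|^2\le C\Big(1+\frac\epsilon\tau\Big)|t-t'|,\tag{1.2}$$
$$N(t',\tau')\ge N(t,\tau)-C\Big(1+\frac\epsilon{\tau'}\Big)\frac{|t-t'|}{\log(\tau/\tau')}.\tag{1.3}$$

The proof also applies under a lower Ricci bound. In that setting, Colding–Naber [CN] proved weak convexity of the regular set, and convexity for noncollapsed limits with two-sided bounds.

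**Theorem E.** *Let $X$ be a noncollapsed pointed Gromov–Hausdorff limit of closed $n$-manifolds with $\operatorname{Ric}\ge-\kappa$. The volume density is constant along the interior of every minimizing geodesic of $X$, and is at least as large there as at the endpoints. In particular, the regular set of $X$ is geodesically convex.*

### 1.3 Method

We replace $\gamma(t)$ by the measure $\nu_{\gamma(t),t;\,t-\tau(t)}$, where $\tau(t)$ vanishes at the endpoints. This gives a competitor for $\gamma$. Its cost exceeds that of $\gamma$ by at most $O(\tau)$, and any variation of the entropy along $\gamma$ lowers the cost by a definite amount. Minimality then yields (1.1).

Several ingredients are borrowed. Running a heat flow along a curve for a variable time is the technique of Daneri–Savaré [DS]. The Hamilton–Jacobi duality is Kuwada's [K]. Lemma 2.1 is a form of the gradient estimates of Flaim–Hupp [FH]. Evolving the potential $f$ by the heat equation appears in Hallgren–Jian [HJ]. The new ingredient is the entropy term in Proposition 2.2, whose denominator $-\partial_\tau\mathcal N$ is what forces the density to be constant.

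## 2. A pointwise inequality

In §§2–3 the flow is smooth and closed, and $\Box=\partial_t-\Delta$. We use
$$\partial_t\,dg_t=-R\,dg_t,\qquad \frac d{ds}\int u\,d\nu_{x,t;s}=\int\Box u\,d\nu_{x,t;s}.\tag{2.1}$$
If $\Box w=0$, we also have the standard identities
$$\Box|\nabla w|^2=-2|\nabla^2w|^2,\qquad \Box\Delta w=2\langle \operatorname{Ric},\nabla^2w\rangle,\qquad \Box R=2|\operatorname{Ric}|^2.\tag{2.2}$$
For fixed $s$, write $Pw(x,t)=\int w\,d\nu_{x,t;s}$ for the heat flow starting from $w$ at time $s$.

**Lemma 2.1.** *For $w\in C^\infty(M)$, $\alpha,\beta\in\mathbb R$ and $\tau=t-s>0$,*
$$\big(|\nabla Pw|^2+2\beta\Delta Pw-\beta^2R\big)(x,t)\le\int\big(|\nabla w|^2+2\alpha\Delta w-\alpha^2R\big)\,d\nu_{x,t;s}+\frac{n(\beta-\alpha)^2}{2\tau}.$$

*Proof.* Let $h$ be the affine function of time with $h(s)=\alpha$ and $h(t)=\beta$. Put
$$B=|\nabla Pw|^2+2h\,\Delta Pw-h^2R,\qquad T=\nabla^2Pw-h\operatorname{Ric}.$$
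By (2.2), $\Box B=-2|T|^2+2h'\operatorname{tr}T\le \frac n2(h')^2$. Integrate from $s$ to $t$ using (2.1). ∎

Now let $r\mapsto(x(r),t(r),s(r))$ be a $C^1$ curve with $\tau=t-s>0$. Dots denote $r$-derivatives. Put $\mu_r=\nu_{x,t;s}$ and $N(r)=\mathcal N_{x,t}(\tau)$. The symbol $\partial_\tau\mathcal N$ denotes the scale derivative at a fixed base point.

**Proposition 2.2.** *We have $\partial_\tau\mathcal N\le0$, and $\dot N=0$ wherever $\partial_\tau\mathcal N=0$. With the convention $0/0=0$, every Lipschitz function $u$ on $M$ satisfies*
$$2\frac d{dr}\int u\,d\mu_r-\int\big(|\nabla u|^2-\dot s^2R\big)\,d\mu_r+\frac{\dot N^2}{-\partial_\tau\mathcal N}\ \le\ |\dot x|^2_{g(t)}+\dot t^2R(x,t)+\frac{n\dot\tau^2}{2\tau}.\tag{2.3}$$
*The integrands are evaluated at time $s$.*

*Proof.* Fix $r$, and write $d\mu_r=d\mu=(4\pi\tau)^{-n/2}e^{-f}dg_s$. Put
$$k=\frac n{2\tau},\qquad \bar R=\int R\,d\mu,\qquad \mathsf D(w)=\frac d{dr}\int w\,d\mu_r ,$$
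where $w$ is a fixed function on $M$. Since $\int\Delta w\,d\mu=\int\langle\nabla w,\nabla f\rangle\,d\mu$, (2.1) gives
$$\mathsf D(w)=\langle\nabla Pw,\dot x\rangle+\dot t\,\Delta Pw-\dot s\int\langle\nabla w,\nabla f\rangle\,d\mu .\tag{2.4}$$

Differentiating $\mu_r(M)=1$ gives $\int\dot f\,d\mu=-k\dot\tau-\dot s\bar R$. Hence
$$\dot N=\mathsf D(f)-k\dot\tau-\dot s\bar R.\tag{2.5}$$
The special case $(\dot x,\dot t,\dot s)=(0,0,-1)$ is the familiar formula
$$\partial_\tau\mathcal N=\int|\nabla f|^2d\mu+\bar R-k.\tag{2.6}$$

Let $\lambda\in\mathbb R$. In (2.4), use $2\langle\nabla Pw,\dot x\rangle\le|\nabla Pw|^2+|\dot x|^2$. Then apply Lemma 2.1 with $\beta=\dot t$ and $\alpha=\dot s-\lambda$. This gives
$$2\mathsf D(w)\le|\dot x|^2+\dot t^2R+\int\big(|\nabla w|^2-2\lambda\langle\nabla w,\nabla f\rangle\big)d\mu-(\dot s-\lambda)^2\bar R+k(\dot\tau+\lambda)^2 .$$

Take $w=u+\lambda f$ with $u$ smooth. The integrand becomes $|\nabla u|^2-\lambda^2|\nabla f|^2$. By (2.5), the left side is $2\mathsf D(u)+2\lambda(\dot N+k\dot\tau+\dot s\bar R)$. The terms $2\lambda k\dot\tau$ and $2\lambda\dot s\bar R$ appear on both sides and cancel. By (2.6), what remains is
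$$2\mathsf D(u)-\int|\nabla u|^2d\mu+\dot s^2\bar R+2\lambda\dot N+\lambda^2\partial_\tau\mathcal N\le|\dot x|^2+\dot t^2R+k\dot\tau^2 .$$

This holds for every $\lambda$, which gives the first two assertions. Maximizing in $\lambda$ gives (2.3). Both terms involving $u$ are continuous on $W^{1,2}(M)$, so the inequality extends to Lipschitz $u$. ∎

Taking $u=0$ and $\dot t=\dot s=0$ gives $|\nabla\mathcal N|^2\le-\partial_\tau\mathcal N$. By (2.6), this sharpens Bamler's gradient bound [B1, Theorem 5.9].

## 3. The Harnack inequality

**Lemma 3.1.** *Let $N(r,\tau)=\mathcal N_{x(r),t(r)}(\tau)$ along a piecewise $C^1$ spacetime curve defined on an interval $J$. Put*
$$e=\frac{(\partial_rN)^2}{-\tau\partial_\tau N},\qquad E(\tau)=\int_Je(r,\tau)\,dr .$$
*Then, for $r,r'\in J$ and $0<\tau'<\tau$,*
$$N(r',\tau')\ge N(r,\tau)-\frac{|r-r'|}{\log^2(\tau/\tau')}\int_{\tau'}^\tau E(\sigma)\frac{d\sigma}\sigma .$$

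*Proof.* We integrate along paths, as in Li–Yau [LY], and then average. Put $\Lambda=\frac12\log(\tau/\tau')$. For $\ell\in[\log\tau-\Lambda,\log\tau]$, consider the path
$$\xi\mapsto\big(r+\xi(r'-r),\ \exp(\ell-\xi\Lambda)\big),\qquad 0\le\xi\le1.$$
Its second coordinate $\sigma$ stays in $[\tau',\tau]$. Along the path,
$$\frac{dN}{d\xi}=(r'-r)\,\partial_rN+\Lambda\,(-\sigma\,\partial_\tau N)\ge-\frac{(r'-r)^2}{4\Lambda}\,e .$$
Since $N$ is nonincreasing in the scale,
$$N(r',\tau')-N(r,\tau)\ge-\frac{(r'-r)^2}{4\Lambda}\int_0^1e\big(r+\xi(r'-r),\exp(\ell-\xi\Lambda)\big)\,d\xi .$$
Average over $\ell$, apply Fubini's theorem, and use $4\Lambda^2=\log^2(\tau/\tau')$. ∎

### Proof of Theorem D

**The competitor.** Fix $0<\sigma\le\delta/4$. We prove (1.1) at scale $\sigma$. Put
$$\chi(t)=\min\Big\{1,\frac{t-a}\delta,\frac{b-t}\delta\Big\},\qquad\tau(t)=\sigma\chi(t)^2,\qquad s(t)=t-\tau(t).$$
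Then $|\dot s-1|\le2\sigma/\delta\le\frac12$, so $s$ is a bi-Lipschitz homeomorphism of $[a,b]$. Also
$$\int_a^b\frac{n\dot\tau^2}{2\tau}\,dt=2n\sigma\int_a^b\dot\chi^2\,dt=\frac{4n\sigma}\delta.\tag{3.1}$$
Let $\mu_t=\nu_{\gamma(t),t;s(t)}$.

**The value function.** Let $\psi(z,s)$ be the infimum of $\int_a^s\omega(|\dot c|^2+R)\,dt$ over curves $c$ from $(\gamma(a),a)$ to $(z,s)$. It is standard that $\psi$ is locally Lipschitz on $M\times(a,b]$.

At a point of differentiability, extending curves with velocity $v$ gives $\partial_s\psi+\langle\nabla\psi,v\rangle\le\omega(|v|^2+R)$. Choosing $v=\nabla\psi/(2\omega)$ yields
$$\partial_s\psi\le\omega R-\frac{|\nabla\psi|^2}{4\omega}\qquad\text{almost everywhere.}\tag{3.2}$$

The function $H(t)=\int\psi(\cdot,s(t))\,d\mu_t$ is locally Lipschitz on $(a,b)$. For almost every $t$, the function $\psi$ is differentiable at almost every point of $M\times\{s(t)\}$. At such a time, put
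$$\tilde\omega=\frac{\omega(s(t))}{\dot s(t)},\qquad u=\frac{\psi(\cdot,s(t))}{2\tilde\omega}.$$
Differentiating under the integral and using (3.2), then (2.3) with $r=t$, we get
$$\begin{aligned}H'&\le\tilde\omega\Big[2\mathsf D(u)-\int\big(|\nabla u|^2-\dot s^2R\big)d\mu_t\Big]\\&\le\tilde\omega\Big[|\dot\gamma|^2+R+\frac{n\dot\tau^2}{2\tau}-\frac{\dot N^2}{-\partial_\tau\mathcal N}\Big].\end{aligned}\tag{3.3}$$

**The endpoints.** As $t\nearrow b$, we have $\mu_t\to\delta_{\gamma(b)}$, so $H(t)\to L(\gamma(a),\gamma(b))$.

Near $a$, choose a smooth function $q$ on $M$ comparable to $d_{g(a)}(\gamma(a),\cdot)^2$. Comparison with $g(a)$-geodesics gives
$$\psi(z,s)\le C'\Big(\frac{q(z)}{s-a}+s-a\Big),$$
where $C'$ may depend on the flow. By (2.1),
$$\int q\,d\mu_t\le q(\gamma(t))+\tau(t)\sup|\Delta q|=O\big((t-a)^2\big).$$
Since $s(t)-a\ge(t-a)/2$, it follows that $\limsup_{t\searrow a}H(t)\le0$.

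**Conclusion.** We have $|\tilde\omega-\omega|\le C\sigma\omega$. Since $R\ge-A$,
$$\int_a^b\omega\,\big||\dot\gamma|^2+R\big|\,dt\le\mathcal L(\gamma)+2A\int_a^b\omega\,dt\le C.\tag{3.4}$$
Integrate (3.3) using (3.1) and (3.4). Keep the entropy term only on $J$, where $\tau\equiv\sigma$ and $\dot s=1$. This gives
$$L(\gamma(a),\gamma(b))\le\mathcal L(\gamma)+C\sigma-(\min\omega)\int_J\frac{(\partial_tN)^2}{-\partial_\tau N}(t,\sigma)\,dt,$$
which is (1.1).

By (2.6), $-\tau\partial_\tau N\le n/2+A\tau$, so (1.2) follows from (1.1) by Cauchy–Schwarz. Lemma 3.1 gives (1.3). ∎

For Theorem C we need a version inside one time slice. We use Perelman's distance estimates [P, Lemma 8.3], in the following form.

- If $|\mathrm{Rm}|\le\delta^{-2}$ on $B_{g(t)}(p,\delta)$, then $\Box\, d_{g(t)}(p,\cdot)\ge-C_n/\delta$ outside $B_{g(t)}(p,\delta/3)$, in the barrier sense.
- If the same bound also holds around $q$, then $\frac d{dt}d_{g(t)}(p,q)\ge-C_n/\delta$.

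**Proposition 3.2.** *Suppose that $|\mathrm{Rm}|\le\delta^{-2}$ on the $\delta$-balls about $p$ and $q$ at all times in $[t-\tau,t]$. Let $c:[0,l]\to M$, with $l>2\delta$, be a piecewise $C^1$ curve from $p$ to $q$ of unit speed for $g(t)$. Then $N(r,\tau)=\mathcal N_{c(r),t}(\tau)$ satisfies*
$$\int_\delta^{l-\delta}\frac{(\partial_rN)^2}{-\tau\partial_\tau N}\,dr\le\frac{2\big(l-d_{g(t-\tau)}(p,q)\big)}\tau+\frac{C_n}\delta .$$

*Proof.* Choose a smooth convex function $\zeta$ that is constant on $[0,\delta/2]$, equals the identity on $[\delta,\infty)$, and has $\zeta''\le C/\delta$. Then $\zeta(r)\ge r$, and $\Box\,\zeta(d(p,\cdot))\ge-C_n/\delta$ on all of $M$ in the barrier sense.

Put $s=t-\tau$ and $u=d_{g(s)}(p,\cdot)$. The maximum principle gives
$$Pu(c(\delta),t)\le\zeta\big(d_{g(t)}(p,c(\delta))\big)+C_n\tau/\delta\le\delta+C_n\tau/\delta .$$
Since $u\ge d_{g(s)}(p,q)-d_{g(s)}(q,\cdot)$, the same bound at $q$ gives
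$$Pu(c(l-\delta),t)\ge d_{g(s)}(p,q)-\delta-C_n\tau/\delta .$$
Finally, (2.3) with $\dot t=\dot s=0$ and $|\nabla u|\le1$ gives
$$2\frac d{dr}Pu(c(r),t)+\frac{(\partial_rN)^2}{-\partial_\tau N}\le2 .$$
Integrate over $[\delta,l-\delta]$ and divide by $\tau$. ∎

## 4. General limit spaces

We use the following known facts.

**(Z1)** [FL, Theorems 1.3 and 1.5]. The space $Z$ is proper and $\mathcal R$ is open. There are time-preserving embeddings $\phi_i$ of an open exhaustion of $\mathcal R$ into the spacetimes of the $M_i$. The pulled-back metrics and time vector fields converge locally smoothly. Points $y_i$ converge to $y\in\mathcal R$ if and only if $\phi_i^{-1}(y_i)$ is defined for large $i$ and converges to $y$.

**(Z2)** [FL, Lemma 7.2]. If $z_i\to z$ and $\mathfrak t(z)-\tau\in I$, then $\mathcal N_{z_i}(\tau)\to\mathcal N_z(\tau)$. By a diagonal argument, $\mathcal N_z(\tau)$ is continuous in $z$. Hence $\Theta=\sup_\tau\mathcal N(\tau)$ is lower semicontinuous.

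**(Z3)** [B1, Theorems 10.2 and 10.4], passed to the limit by [FL, Lemmas 7.2 and 7.5]. There are $\varepsilon_n>0$ and $\theta_0(n,Y)\in(0,\frac1{16}]$ such that, when $\mathfrak t(z)-2r^2\in I$,
$$\mathcal N_z(r^2)\ge-\varepsilon_n\ \Rightarrow\ r_{\rm Rm}(z)\ge\varepsilon_nr,\qquad r_{\rm Rm}(z)\ge r\ \Rightarrow\ \mathcal N_z(\theta_0r^2)\ge-\varepsilon_n/2 .$$

If $[a,b]\subset I$, the approximating flows exist for a definite time before $a$. By the maximum principle, their scalar curvatures are uniformly bounded below on $[a,b]$.

### Proof of Theorem B

**Part 1.** Apply (1.3) to the approximating curves with $\tau$ and $\tau'$ fixed. By (Z2), in the limit
$$\mathcal N_{\gamma(t')}(\tau')\ge\mathcal N_{\gamma(t)}(\tau)-\frac{C|t-t'|}{\log(\tau/\tau')}\qquad(t,t'\in J,\ \ 0<\tau'<\tau\le\delta/4).\tag{4.1}$$
Let $\tau'\to0$ and then $\tau\to0$. This gives $\Theta(\gamma(t'))\ge\Theta(\gamma(t))$.

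The roles of $t$ and $t'$ are symmetric and $\delta$ is arbitrary, so $\Theta\circ\gamma$ is constant on $(a,b)$. Lower semicontinuity gives the endpoint inequality. The last assertion follows from $\Theta\le 0$ and $\mathcal R=\{\Theta=0\}$.

**Part 2.** By (Z1), for each compact $W\subset\mathcal R$ there are $\epsilon_i\to0$ such that all time-parametrized curves $\beta$ in $W$ satisfy
$$|\mathcal L(\phi_i\circ\beta)-\mathcal L(\beta)|\le\epsilon_i\Big(1+\int_a^b|\dot\beta|^2dt\Big).\tag{4.2}$$
Hence $\limsup L_i(\phi_ix,\phi_iy)\le L_{\mathcal R}(x,y)$.

It remains to treat the case $L_\infty:=\liminf L_i(\phi_ix,\phi_iy)<\infty$. Pass to a subsequence realizing $L_\infty$, and let $\gamma_i$ be minimizers in $M_i$.

We first show that the $\gamma_i$ are equicontinuous, arguing as in [LW, Lemma 4.1]. Let $s<t$ and $\tau=t-s$. By (3.4), the reduced distance from $(\gamma_i(t),t)$ to $(\gamma_i(s),s)$ is at most
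$$\frac1{2\sqrt\tau}\int_s^t\sqrt{t-t'}\,\big(|\dot\gamma_i|^2+R\big)\,dt'\le C .$$
Let $(z,s)$ be an $H_n$-center of $(\gamma_i(t),t)$, so that $\int d_{g_i(s)}(z,\cdot)^2\,d\nu_{\gamma_i(t),t;s}\le H_n\tau$ [B1, Proposition 3.12]. Perelman's lower bound [P, Corollary 9.5] and Bamler's upper bound [B1, Theorem 7.2] for the heat kernel give
$$(4\pi\tau)^{-n/2}e^{-C}\le K_i(\gamma_i(t),t;\gamma_i(s),s)\le Ce^Y\tau^{-n/2}\exp\Big(-\frac{d_{g_i(s)}(z,\gamma_i(s))^2}{9\tau}\Big).$$
Thus $d_{g_i(s)}(z,\gamma_i(s))\le C\sqrt\tau$. By the definition of $d_i^*$,
$$d_i^*\big((\gamma_i(s),s),(\gamma_i(t),t)\big)\le\max\big\{\sqrt\tau,\ d^{g_i(s)}_{W_1}(\delta_{\gamma_i(s)},\nu_{\gamma_i(t),t;s})\big\}\le C\sqrt\tau .$$

By Arzelà–Ascoli, a subsequence converges to a limit minimizer $\gamma$ from $x$ to $y$. By part 1, $\gamma$ lies in $\mathcal R$. By (Z1), the curves $\beta_i=\phi_i^{-1}\circ\gamma_i$ are defined for large $i$ and converge uniformly to $\gamma$.

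By (4.2), the $\beta_i$ have bounded energy and $\mathcal L(\beta_i)\to L_\infty$. So $L_{\mathcal R}(x,y)\le L_\infty$, which proves the convergence. By weak lower semicontinuity, $\gamma$ is an $H^1$ curve with $\mathcal L(\gamma)\le L_{\mathcal R}(x,y)$. It is therefore a minimizer in the smooth spacetime $\mathcal R$, and hence smooth.

**Part 3.** Let $\beta_j\to\gamma$ be the given curves in $\mathcal R$. By (Z1), (4.2) and part 2, we can choose $i_j\nearrow\infty$ so that $\phi_{i_j}\circ\beta_j$ is uniformly $1/j$-close to $\beta_j$, and its $\mathcal L$-length and defect are within $1/j$ of those of $\beta_j$. These curves exhibit $\gamma$ as a limit minimizer. ∎

### Proof of Theorem C

We may assume that the worldlines are distinct and defined on a compact interval $I_0\subset I$. By (Z1), there are points $p^i,q^i\in M_i$ whose worldlines converge to $p_t,q_t$ on $I_0$. For each small $\delta$ and all large $i$, we have $|\mathrm{Rm}|\le\delta^{-2}$ on their $\delta$-balls at all times in $I_0$.

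Put $D_i(t)=d_{g_i(t)}(p^i,q^i)$. By Perelman's estimate, $D_i(t)+Ct$ is nondecreasing, with $C$ independent of $i$. By Helly's theorem, a subsequence converges pointwise to a function $D:I_0\to[0,\infty]$ with $D(t)+Ct$ nondecreasing. By (Z1),
$$D(t)\le d_{g_t}(p_t,q_t),$$
where $d_{g_t}$ is the intrinsic distance of $\mathcal R_t$.

Monotone functions are differentiable almost everywhere. So, for almost every $t$ with $D(t)<\infty$, there is $\Lambda<\infty$ such that
$$D(t)-D(t-\sigma)\le\Lambda\sigma\qquad\text{for all small }\sigma>0.\tag{4.3}$$
Fix such a time $t$.

*Claim.* Let $c_i:[0,l_i]\to M_i$ be piecewise $C^1$ curves from $p^i$ to $q^i$, of unit speed for $g_i(t)$, with $l_i\to D(t)$. Then a subsequence converges uniformly to a curve $c$ in $\mathcal R_t$.

Since $d_i^*\le d_{g_i(t)}$ on the slice, a subsequence converges uniformly to a curve $c$ in $Z_t$. Proposition 3.2 bounds the quantity $E$ of Lemma 3.1, taken on $[\delta,l_i-\delta]$, by
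$$E_i(\sigma)\le\frac{2\big(l_i-D_i(t-\sigma)\big)}\sigma+\frac{C_n}\delta .$$
On a fixed interval $[\tau',\tau]$ of small scales, the right side is uniformly bounded. By (4.3), its pointwise limit is at most $2\Lambda+C_n/\delta$. Lemma 3.1, dominated convergence and (Z2) give
$$\mathcal N_{c(r')}(\tau')\ge\mathcal N_{c(r)}(\tau)-\Big(2\Lambda+\frac{C_n}\delta\Big)\frac{|r-r'|}{\log(\tau/\tau')}\qquad\big(r,r'\in(\delta,D(t)-\delta)\big).$$
As before, $\Theta\circ c$ is constant on the interior. It vanishes near the regular endpoints, which proves the claim.

First apply the claim to minimizing geodesics $c_i$. By (Z1), the limit has length at most $D(t)\le d_{g_t}(p_t,q_t)$. So it is a minimizing geodesic of $\mathcal R_t$, and $D(t)=d_{g_t}(p_t,q_t)$.

Now let $\bar c$ be a minimizing geodesic from $p_t$ to $q_t$ in the completion of $\mathcal R_t$. It is a uniform limit of curves in $\mathcal R_t$ whose lengths tend to $D(t)$. Transplant these by $\phi_i$ along a diagonal subsequence, join their ends to $p^i,q^i$ by short segments, and apply the claim. It follows that the natural $1$-Lipschitz map from the completion to $Z$ sends $\bar c$ into $\mathcal R_t$. A $d_{g_t}$-Cauchy sequence whose limit in $Z$ is regular converges in $\mathcal R_t$. Hence $\bar c$ lies in $\mathcal R_t$.

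For the last assertion, consider the pairs joined by a minimizing geodesic of their slice. They form the image, under $(p,v)\mapsto(p,\exp_pv)$, of the set $\{d_{g_t}(p,\exp_pv)\ge|v|\}$. This set is $\sigma$-compact because $d_{g_t}(p,q)$ is jointly upper semicontinuous, so its image is measurable. Cover $\mathcal R$ by countably many product domains and apply Fubini's theorem. ∎

## 5. Proof of Theorem A

By [FL, Theorem 1.9], $\mathcal R_{-1}$ is connected, and there are self-similarities $\Psi_\eta$ of $Z_{<0}$ for $\eta>0$. They multiply time by $\eta$ and $d_Z$ by $\sqrt\eta$. On $\mathcal R_{<0}$ they are parabolic rescalings of the Ricci flow spacetime. For $x\in\mathcal R_{-1}$, the curve $\eta\mapsto\Psi_\eta(x)$ has velocity $-\partial_{\mathfrak t}+\nabla F$, where $F$ is extended invariantly.

Bounded solutions of the heat equation on the regular part are represented by the heat kernel [FL, Lemma 5.22]. So $\Psi_\eta$ maps conjugate heat kernels to conjugate heat kernels, and
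$$\mathcal N_{\Psi_\eta(x)}(\eta\tau)=\mathcal N_x(\tau)\tag{5.1}$$
for $x\in\mathcal R_{-1}$. Since $d_Z\le d_X$ on $X$, continuity extends (5.1) to all of $X$.

We use the soliton lift of Li–Wang [LW, Proposition 5.1]. Take $[a,b]=[-4,-1]$ and $\omega=\sqrt{-t}$. For $c:[0,1]\to X$, define
$$\hat c(-\eta)=\Psi_\eta(z(\eta)),\qquad z(\eta)=c\big(2-2\eta^{-1/2}\big),\qquad1\le\eta\le4 .$$
If $c$ is a regular curve, the integrand of $\mathcal L(\hat c)$ is
$$\sqrt\eta\,\Big(\eta^{-1}R+\eta\,\big|z'+\eta^{-1}\nabla F\big|^2\Big)=\eta^{3/2}|z'|^2+\frac d{d\eta}\big(2\sqrt\eta\,F(z)\big).$$
Therefore
$$\mathcal L(\hat c)=4F(c(1))-2F(c(0))+\int_0^1|\dot c|^2 .$$
Every time-parametrized curve in $\mathcal R_{[-4,-1]}$ is a lift. So the defect of $\hat c$ relative to $L_{\mathcal R}$ is $\int_0^1|\dot c|^2-d_X(c(0),c(1))^2$.

**Part 1.** Let $c$ be a minimizing geodesic of length $l$. Choose regular points within $j^{-2}$ of the points $c(k/j)$, $0\le k\le j$. Join consecutive ones by constant-speed regular curves of length at most $l/j+3j^{-2}$.

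The resulting curves converge uniformly to $c$ and have energy at most $(l+3/j)^2$. Their lifts converge uniformly to $\hat c$, with defects tending to $0$. By Theorem B(3), $\hat c$ is a limit minimizer. Theorem B(1) and (5.1) now give part 1.

**Part 2.** The curves approximating $\hat c$ eventually have $\mathcal L\le4D+D^2+1$. Since $Z$ is ancient, $R_{g_i}\ge-1$ on $[-4,-1]$ for large $i$. So the constant in (4.1), with $\delta=\frac14$, depends only on $n$ and $D$.

Parameters in $[\frac13,\frac23]$ correspond to times in $J$. By (4.1), (5.1) and monotonicity in the scale, there is $C_1(n,D)$ with
$$\mathcal N_{c(s')}(\tau'/4)\ge\mathcal N_{c(s)}(\tau)-\frac{C_1}{\log(\tau/\tau')}\qquad\big(s,s'\in[\tfrac13,\tfrac23],\ \ 0<\tau'<\tau\le\tfrac1{16}\big).$$
If $\rho(c(s))>0$, take $\tau=\theta_0\rho(c(s))^2$ and $\tau'=\tau\exp(-2C_1/\varepsilon_n)$. The two implications in (Z3) give
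$$\rho(c(s'))\ge C_2^{-1}\rho(c(s))\qquad\big(s,s'\in[\tfrac13,\tfrac23]\big),$$
with $C_2=C_2(n,Y,D)$.

Apply this to the subgeodesics $c|_{[0,3s]}$ with $s\le\frac13$. It shows that $\rho\circ c$ varies by at most a factor $C_2$ on $[s,2s]$. The same holds near the other endpoint. Iterating gives
$$m(s)^C\rho(c(\tfrac12))\le\rho(c(s))\le m(s)^{-C}\rho(c(\tfrac12)),$$
which proves the first inequality.

By its definition, $\rho$ is $1$-Lipschitz on $X$. If $\rho\ge\rho_0$ at both endpoints, then $\rho(c(s))\ge\rho_0/2$ whenever $m(s)\le\rho_0/(2D)$. For the remaining parameters $s'$, use the first inequality with $s=\rho_0/(2D)$ and enlarge $C$. ∎

## 6. Proof of Theorem E

Let $(M,g)$ be closed with $\operatorname{Ric}\ge-\kappa g$, where $\kappa\ge0$. On $[0,1]$ put
$$g(t)=(1+2\kappa t)g,\qquad\mathcal S=-\kappa g,\qquad S=\operatorname{tr}_{g(t)}\mathcal S=-\frac{n\kappa}{1+2\kappa t}.$$
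Then (2.1) and (2.2) hold with $(\mathcal S,S)$ in place of $(\operatorname{Ric},R)$, except that the first identity in (2.2) becomes $\Box|\nabla w|^2\le-2|\nabla^2w|^2$. This has the sign needed in Lemma 2.1. The proof of Theorem D used no other property of Ricci flow, so Theorem D holds for $g(t)$.

Take $\omega=(1+2\kappa t)^{-1}$. Then $\mathcal L(\gamma)$ is the energy $\int_0^1|\dot\gamma|_g^2\,dt$ plus a constant. Every minimizing geodesic $c:[0,1]\to X$ is a uniform limit of broken geodesics in the approximating manifolds whose energies converge to that of $c$. Their defects tend to $0$.

Let $p_\sigma$ be the static heat kernel, and put
$$H_x(\sigma)=-\int p_\sigma(x,\cdot)\log p_\sigma(x,\cdot)\,d\mathcal H^n-\frac n2\log(4\pi\sigma)-\frac n2 .$$
A change of time gives
$$\mathcal N_{x,t}(\tau)=H_x(\sigma)+O(n\kappa\tau),\qquad\sigma=\int_{t-\tau}^t\frac{dt'}{1+2\kappa t'} .$$

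The quantity $H_x(\sigma)$ is continuous under noncollapsed pointed convergence. This follows from volume convergence [CC], heat kernel convergence [AHT, Theorem 3.3], and the Gaussian bounds [LY].

Let $\vartheta(x)$ be the volume density at $x\in X$. Each tangent cone at $x$ is a metric cone [CC], whose heat kernel at the vertex is $\vartheta(x)^{-1}(4\pi\sigma)^{-n/2}e^{-d^2/4\sigma}$. Applying the continuity to blow-ups at $x$ gives $H_x(\sigma)\to\log\vartheta(x)$ as $\sigma\to0$.

Now pass (1.3) to the limit, let $\tau'\to0$, and then let $\tau\to0$. This shows that $\vartheta\circ c$ is constant on $(0,1)$. The remaining assertions hold because $\vartheta$ is lower semicontinuous, $\vartheta\le1$, and the regular set is $\{\vartheta=1\}$ [CC]. ∎
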